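\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\capa}{cap}

\title{Ising random currents and infinite loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We split the sourceless random current of the Ising model on $\Z^d$ into loops by pairing its edges uniformly at random at every vertex. This is the one-component case of the random wire model. For $d\geq 50$ we prove that infinite loops exist if and only if $\beta>\beta_c$. Thus the loops become infinite exactly when the spins order. We also show that, throughout the ordered phase, the probability that a large box meets no infinite loop decays at least polynomially. The proof uses no expansion in the temperature or in $1/d$.
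\end{abstract}

\maketitle

\section{Introduction}
Random currents were introduced by Griffiths, Hurst and Sherman \cite{GHS70} and developed by Aizenman \cite{Aiz82}. A sourceless current is a random multigraph with even degrees. If its edges are paired uniformly at each vertex, it splits into loops, which are the loops of the representation of Symanzik \cite{Sym69} and of Brydges, Fr\"ohlich and Spencer \cite{BFS82}. Benassi and Ueltschi \cite{BU20} included this model in a family of \emph{random wire models}, in which a loop weight $\alpha$ corresponds to spins with $\alpha$ components. They conjectured that these models have long loops at strong coupling when $d\geq3$.

For integer $\alpha\geq2$, loop connections can be expressed through spin correlations, and long loops come from the breaking of a continuous symmetry; see \cite{BU20} and Quitmann and Taggi \cite{QT23}. In the Ising case $\alpha=1$ there is no such symmetry, and the spins do not see the pairings. Given the current, the loops are the trajectories of a Lorentz mirror model on a random graph.

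Infinite loops in such unweighted models are hard to construct. For the interchange process they were obtained by Elboim and Sly \cite{ES22} for $d\geq5$, and recently by Klippel \cite{Kli26} for $d\geq3$. Both results need a large parameter. Moreover, the cycles of that process remain finite strictly beyond the percolation threshold of the underlying graph \cite{Muh21}, so an infinite cluster does not guarantee an infinite loop.

For the Ising current, Duminil-Copin \cite[Question 1]{DC16} asked the weaker question of whether an infinite \emph{cluster} appears at $\beta_c$. Hansen, Kj\ae r and Klausen \cite{HKK23} proved that there is one for large $\beta$, and that the mean cluster size is infinite for all $\beta>\beta_c$; see also \cite{HK26}. In this paper we determine the exact threshold for infinite \emph{loops} in high dimensions.

Distances are measured in the sup norm, and $B(x,R)$ is the closed ball of radius $R$ in $\Z^d$. Let $\Lambda=B(0,n)$, and let $E$ be the set of nearest-neighbour edges with an endpoint in $\Lambda$. An edge is \emph{inner} if both endpoints are in $\Lambda$, and \emph{outer} otherwise.

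\begin{definition}
A \emph{current} is a vector $m\in\{0,1,2,\dots\}^E$ such that $\deg(x):=\sum_{e\ni x}m_e$ is even for every $x\in\Lambda$. We replace each edge $e$ by $m_e$ parallel \emph{links}, labelled $1,\dots,m_e$. A \emph{wiring} consists of a current and, at each $x\in\Lambda$, a pairing of the link ends at $x$. For $\beta>0$, the measure $\PP_n$ gives a wiring the probability
$$\frac1Z\prod_{e\in E}\frac{\beta^{m_e}}{m_e!}\prod_{x\in\Lambda}\frac1{(\deg(x)-1)!!},$$
where $(-1)!!=1$. Following the pairs, we split the links into \emph{strands}. A strand is either a closed loop or a path whose first and last links are outer.
\end{definition}

So $m$ is the sourceless current with plus boundary condition, and given $m$ the pairings are independent and uniform. As $n\to\infty$, the measures $\PP_n$ converge to a translation-invariant measure $\PP_\beta$ \cite{ADS15}. The free boundary condition gives the same limit \cite{Rao20}. Under $\PP_\beta$ a strand is either closed or bi-infinite, and in the second case we call it an \emph{infinite loop}. Let $\beta_c$ be the critical inverse temperature of the Ising model on $\Z^d$. Our main result is

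\begin{theorem}\label{thm1}
Let $d\geq50$. If $\beta>\beta_c$, then $\PP_\beta$-almost surely there is an infinite loop. If $\beta\leq\beta_c$, then $\PP_\beta$-almost surely there is none.
\end{theorem}

The second statement follows from known results. We will deduce the first from

\begin{theorem}\label{thm2}
Let $d\geq50$ and $\beta>\beta_c$. There is $C<\infty$ such that for all $R\geq1$,
$$\PP_\beta\big(\text{no infinite loop visits }B(0,R)\big)\leq CR^{-1/36}.$$
\end{theorem}

\begin{remark}
The dimension bound does not depend on $\beta$. We have not optimized it, and we expect both theorems to hold for all $d\geq3$, but our proof does not give this. It also does not give the stronger predictions of \cite{BU20} on loops of length proportional to the volume.
\end{remark}

\begin{remark}
An infinite loop lies in an infinite cluster, so Theorem \ref{thm1} contains a positive answer to the question from \cite{DC16} in these dimensions.
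\end{remark}

To prove Theorem \ref{thm2} we mark links with a small probability $p$, and keep the strands which carry a mark or reach the boundary. The Ising model on the complement of these strands has susceptibility $O(p^{-2})$. Since $\beta>\beta_c$, they must therefore form barriers in a randomly oriented plane. We then show that these barriers survive as $p$ decreases to $0$.

Several of our tools come from elsewhere. Conditioning on the loops that avoid a set of pins is also central in \cite{Kli26}. The combination of the BEST theorem with Wilson's algorithm was used by Halberstam and Hutchcroft \cite{HH24}. The martingale in Lemma \ref{lemforest} is a directed variant of the one in Morris \cite{Mor03} and Lyons, Morris and Schramm \cite{LMS08}. The removal of poorly expanding sets is in the spirit of Vir\'ag \cite{Vir00}. Sprinkling across gaps of sublogarithmic width follows Benjamini and Tassion \cite{BT17} and Severo \cite{Sev23}. The change of target in Lemma \ref{lemwalk} plays the role that locality \cite{LSW01} plays for percolation explorations.

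Section \ref{secpre} collects the known results that we need. Section \ref{secvac} bounds the susceptibility off the pinned strands, and Section \ref{secper} proves the persistence estimates. The two theorems are proved in Section \ref{secinf}.

\section{Preliminaries}\label{secpre}
Until the proof of Theorem \ref{thm1} we fix $d\geq50$ and $\beta>\beta_c$. The constants $c,C>0$ depend only on $d$ and $\beta$, and may change from line to line. We write $\PP$ and $\EE$ for $\PP_n$ and its expectation, extended to any auxiliary randomness.

\subsection{Currents}
Let $\langle\cdot\rangle^+_\Lambda$ be the Ising measure with plus boundary condition. For $E'\subset E$,
$$\PP(m_e\text{ is even for all }e\in E')=(\cosh\beta)^{|E'|}\Big\langle\prod_{xy\in E'}e^{-\beta\sigma_x\sigma_y}\Big\rangle^+_\Lambda .$$
Given their parities, the $m_e$ are independent Poisson variables of parameter $\beta$, each conditioned on its parity. Plus correlations converge along every exhaustion of $\Z^d$. Hence the wiring seen from $o$ converges in law to $\PP_\beta$, uniformly over $o\in B(0,n/2)$. We also get
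\begin{equation}\label{eqtail}
\PP(m_e\geq t)\leq C\beta^t/t!,\qquad t=1,2,\dots
\end{equation}

\subsection{The ordered phase}
For a finite set $S\subset\Z^d$, let $\langle\cdot\rangle^0_{S,\beta'}$ be the free Ising measure on $S$ at inverse temperature $\beta'$. We set $\langle\sigma_x\sigma_y\rangle^0_{S,\beta'}=0$ unless $x,y\in S$. This correlation is the probability that $x$ and $y$ are connected in the corresponding free FK-Ising measure; see \cite{Gri06}. We use Griffiths' inequalities, which hold for arbitrary even single-spin measures on $[-1,1]$ \cite{Gin70}.

Part (a) below is Bodineau's slab theorem \cite{Bod05}; see also \cite[Theorem 1.1]{Sev23}. Given (a), part (b) is contained in Pisztora's theorem \cite[Theorem 1.2]{Pis96}.

\begin{proposition}\label{propknown}
For every $\beta'>\beta_c$ there are $R_0<\infty$ and $\theta,c_0>0$ with the following properties.
\begin{enumerate}[(a)]
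\item For every $M\geq1$ and every vertex $x$ of $S=[-M,M]^2\times[-R_0,R_0]^{d-2}$, we have $\langle\sigma_0\sigma_x\rangle^0_{S,\beta'}\geq c_0$.
\item Let $B$ be a ball of sufficiently large radius $K$. Under the FK-Ising measure in $B$ at $\beta'$, with any boundary condition, the following has probability at least $1-\exp(-c_0K^{d-1})$: one open cluster inside $B$ has at least $3\theta|B|$ vertices, and every other has at most $\theta|B|$.
\end{enumerate}
\end{proposition}

Let $\beta_1=(\beta+\beta_c)/2$. The next lemma says that a thin tube already transmits order.

\begin{lemma}\label{lemtube}
Let $N$ be large and $K=\lceil\sqrt{\log N}\rceil$. Suppose that $t\leq N$, that $|x_{i+1}-x_i|\leq2$ for $0\leq i<t$, and that the finite set $S$ contains $B(x_i,K+2)$ for $0\leq i\leq t$. Then $\langle\sigma_{x_0}\sigma_{x_t}\rangle^0_{S,\beta_1}\geq e^{-CK}$.
\end{lemma}
\begin{proof}
We work under the free FK-Ising measure on $S$. Since $K^{d-1}/\log N\to\infty$, with probability at least $1/2$ the event of Proposition \ref{propknown}(b) holds in all the balls $B(x_i,K)$ and $B(x_i,K+2)$. In that case the largest clusters of $B(x_i,K)$ and $B(x_{i+1},K)$ have more than $\theta|B(x_i,K+2)|$ vertices, so both lie in the largest cluster of $B(x_i,K+2)$.

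It follows that some fixed $x\in B(x_0,K)$ and $y\in B(x_t,K)$ are connected with probability at least $\frac12(2K+1)^{-2d}$. By the FKG inequality and finite energy, opening shortest paths from $x_0$ to $x$ and from $y$ to $x_t$ costs a factor of at most $e^{CK}$.
\end{proof}

\subsection{Pinned strands}
Give every inner link an independent uniform variable on $[0,1]$, and call the link \emph{$p$-marked} if its variable is at most $p$. A strand is \emph{$p$-pinned} if it contains a $p$-marked link or an outer link. Its links and pairs are then also called $p$-pinned. We omit $p$ from these terms when it is fixed.

Let $T_p$ be the set of vertices of $\Lambda$ visited by $p$-pinned strands. This set increases with $p$.

\section{Correlations off the pinned strands}\label{secvac}
In this section we prove that the pinned strands destroy the order of the Ising model.

\begin{proposition}\label{propsus}
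For all $n$, all $a\in\Lambda$ and all $p\in(0,1)$,
$$\sum_{z\in\Lambda}\EE\,\langle\sigma_a\sigma_z\rangle^0_{\Lambda\setminus T_p,\,\beta(1-p)}\leq Cp^{-2}.$$
\end{proposition}

We first recall the walk expansion of \cite{BFS82}. Let $\mu_0$ be the uniform probability measure on $\{-1,1\}$. For $k\geq1$, let $\mu_k(ds)=(1-s^2)^{k-1}ds/(2^k(k-1)!)$ on $[-1,1]$. Then
\begin{equation}\label{eqmom}
\int s^{2j}\,d\mu_k=\frac{(2j-1)!!}{(2j+2k-1)!!},
\end{equation}
and consequently $\int sf(s)\,d\mu_k=\int f'(s)\,d\mu_{k+1}$ for entire $f$. For a vector $k=(k_x)_{x\in\Lambda}$ of nonnegative integers, put
$$[f]^+_k=\int f(s)\exp\Big(\beta\sum_{xy\in E}s_xs_y\Big)\prod_{x\in\Lambda}\mu_{k_x}(ds_x),$$
where $s_x=1$ for $x\notin\Lambda$. Define $[f]^0_k$ in the same way, but with inner edges only and with $\beta(1-p)$ in place of $\beta$. Note that $Z=[1]^+_0$.

For a nearest-neighbour walk $\gamma=(\gamma_0,\dots,\gamma_t)$, let $|\gamma|=t$ and $k(\gamma)_x=\#\{i:\gamma_i=x\}$. We write $\gamma:y\to z$ for walks from $y$ to $z$ inside $\Lambda$, and $\gamma:y\to\Lambda^c$ for walks from $y$ which end on first leaving $\Lambda$. The identity after \eqref{eqmom} gives
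$$[s_yf]^+_k=[\partial f/\partial s_y]^+_{k+\delta_y}+\beta\sum_{y'\sim y}[s_{y'}f]^+_{k+\delta_y},$$
and similarly for $[\cdot]^0_k$. We iterate this. The remainder tends to zero, because the mass of $\mu_k$ decays faster than exponentially in $k$. We obtain
\begin{align}
[s_y]^+_k&=\sum_{\gamma:y\to\Lambda^c}\beta^{|\gamma|}[1]^+_{k+k(\gamma)},\label{eqw1}\\
[s_ys_z]^+_k&\geq\sum_{\gamma:y\to z}\beta^{|\gamma|}[1]^+_{k+k(\gamma)},\label{eqw2}\\
[s_ys_z]^0_k&=\sum_{\gamma:y\to z}(\beta(1-p))^{|\gamma|}[1]^0_{k+k(\gamma)}.\label{eqw3}
\end{align}
In \eqref{eqw2} we dropped the nonnegative terms of the walks that leave $\Lambda$. Set $\rho(\gamma)=\beta^{|\gamma|}[1]^+_{k(\gamma)}/Z$. By \eqref{eqw1}, we have $\sum_{\gamma:a\to\Lambda^c}\rho(\gamma)\leq1$.

\begin{lemma}\label{lemwalk}
For every $a\in\Lambda$ and every integer $t\geq0$,
$$\sum_{z\in\Lambda}\ \sum_{\gamma:a\to z,\ |\gamma|\leq t}\rho(\gamma)\leq C(t+1)^2.$$
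\end{lemma}
\begin{proof}
Take $R_0$ and $c_0$ from Proposition \ref{propknown}(a) at $\beta$, and consider the slabs
$$S_1=\Z^2\times[-R_0,R_0]^{d-2},\qquad S_2=[-R_0,R_0]^2\times\Z^2\times[-R_0,R_0]^{d-4}.$$
Say that a set $A$ \emph{shields} $z$ if it meets both $z+S_1$ and $z+S_2$. A set $A$ shields each of its own points, and it shields at most $(2R_0+1)^d|A|^2$ points in total.

Suppose that the support of $k$ does not shield $z$. Then $k$ vanishes on one of the two slabs through $z$. We delete all couplings outside that slab. Griffiths' inequalities and Proposition \ref{propknown}(a), applied to $z$ and a vertex outside $\Lambda$, then give $[s_z]^+_k\geq c_0[1]^+_k$. Also $s_z^2=1$, so the second Griffiths inequality gives $[s_y]^+_k[1]^+_k\geq[s_ys_z]^+_k[s_z]^+_k$. Therefore
\begin{equation}\label{eqtarget}
[s_ys_z]^+_k\leq c_0^{-1}[s_y]^+_k\qquad\text{for all }y\in\Lambda.
\end{equation}

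Let $\mathcal W_z$ be the set of walks $\eta=(\eta_0,\dots,\eta_i)$ in $\Lambda$, with $\eta_0=a$ and $i\leq t$, such that $\eta$ shields $z$ and $\eta^-=(\eta_0,\dots,\eta_{i-1})$ does not. Every walk has at most one initial segment in $\mathcal W_z$. A walk $\gamma:a\to z$ with $|\gamma|\leq t$ has exactly one. For $\eta\in\mathcal W_z$, we apply \eqref{eqw2}, \eqref{eqtarget} and \eqref{eqw1} with $k=k(\eta^-)$ and $y=\eta_i$. This gives
$$\sum_{\substack{\gamma:a\to z\\ \gamma\text{ extends }\eta}}\rho(\gamma)\leq\frac{\beta^i[s_ys_z]^+_k}{Z}\leq\frac{\beta^i[s_y]^+_k}{c_0Z}=\frac1{c_0}\sum_{\substack{\gamma:a\to\Lambda^c\\ \gamma\text{ extends }\eta}}\rho(\gamma).$$
Now sum over $\eta$ and $z$. A walk $\gamma:a\to\Lambda^c$ is counted at most once for each point shielded by its first $t+1$ vertices, hence at most $C(t+1)^2$ times.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propsus}]
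For a marked wiring $w$ with $i$ marked and $i'$ unmarked inner links, put
$$W(w)=p^i(1-p)^{i'}\prod_{e}\frac{\beta^{m_e}}{m_e!},\qquad k(w)_x=\frac{\deg(x)}2.$$
Expanding the exponential and using \eqref{eqmom}, we find
$$[1]^+_k=\sum_wW(w)\prod_{x\in\Lambda}\frac1{(2k(w)_x+2k_x-1)!!}.$$
The same sum, restricted to those $w$ which have no pinned strand, equals $[1]^0_k$.

Split $w$ into its pinned part $\tau$ and the rest, and relabel the links of each part in increasing order. On each edge, the number of ways to interleave the two parts is a binomial coefficient, which exactly splits the factor $1/m_e!$. Hence
\begin{equation}\label{eqsplit}
[1]^+_k=\sum_\tau W(\tau)[1]^0_{k+k(\tau)},\qquad \PP(\text{the pinned part is }\tau)=\frac{W(\tau)[1]^0_{k(\tau)}}Z,
\end{equation}
where $\tau$ runs over the marked wirings all of whose strands are pinned.

The support of $k(\tau)$ is $T_p$. Deleting the couplings at its vertices, we get from Griffiths' inequalities that $\langle\sigma_a\sigma_z\rangle^0_{\Lambda\setminus T_p,\beta(1-p)}\leq[s_as_z]^0_{k(\tau)}/[1]^0_{k(\tau)}$. By \eqref{eqw3} and \eqref{eqsplit},
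$$\EE\,\langle\sigma_a\sigma_z\rangle^0_{\Lambda\setminus T_p,\beta(1-p)}\leq\frac1Z\sum_\tau W(\tau)[s_as_z]^0_{k(\tau)}=\sum_{\gamma:a\to z}(1-p)^{|\gamma|}\rho(\gamma).$$
Since $(1-p)^{|\gamma|}=p\sum_{t\geq|\gamma|}(1-p)^t$, Lemma \ref{lemwalk} completes the proof.
\end{proof}

\section{Persistence of the pinned strands}\label{secper}
Throughout this section $N$ is a large integer, and
\begin{equation}\label{eqpar}
p=N^{-8},\qquad\lambda=\lceil N^8\log^2N\rceil,\qquad K=\lceil\sqrt{\log N}\rceil,\qquad D=2K+6.
\end{equation}
We write $T=T_p$. The symbol $o(1)$ refers to $N\to\infty$, uniformly in $n$.

\subsection{The pieces and the core}
We regard $T$ as a multigraph whose edges are the pinned inner links. Let $e(A,A')$ be the number of its edges between disjoint sets $A$ and $A'$. For $x\in T$, let $\deg_T(x)\geq2$ be the number of pinned link ends at $x$, outer links included. Put $\vol(A)=\sum_{x\in A}\deg_T(x)$. By \eqref{eqtail}, we have $\EE\vol(T)\leq C|\Lambda|$.

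Start with $T'=T$. As long as there is a nonempty $A\subset T'$ with
$$|A|\leq N^{23}\quad\text{and}\quad e(A,T'\setminus A)<\vol(A)/N,$$
remove from $T'$ such a set which is minimal under inclusion, breaking ties by a fixed order. The removed sets are the \emph{pieces}, and what remains is the \emph{core} $T^*$. The construction has four properties:
\begin{itemize}
\item it depends only on the set of pinned links;
\item every piece is connected, by minimality;
\item at most $\vol(T)/N$ edges join different parts of the partition;
\item the core satisfies
\begin{equation}\label{eqexp}
e(A,T^*\setminus A)\geq\vol(A)/N\qquad\text{for all }A\subset T^*\text{ with }|A|\leq N^{23}.
\end{equation}
\end{itemize}

A vertex of a piece $A$ is a \emph{seam vertex} if it is within distance $D$ of $T\setminus A$. We will show that seams are rare, and that the core loses few vertices when $p$ decreases.

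\begin{proposition}\label{propseam}
If $n\geq N$, the expected number of seam vertices is at most $N^{-1+o(1)}|\Lambda|$.
\end{proposition}

\begin{proposition}\label{propcore}
If $p-1/\lambda\leq p'\leq p$, then $\EE|T^*\setminus T_{p'}|\leq CN^{-1}(\log N)^2|\Lambda|$.
\end{proposition}

\subsection{Proof of Proposition \ref{propseam}}
For nonempty $A\subset T$, consider the pinned links which are marked or have an endpoint outside $A$. Let $J(A)$ be the set of their ends at vertices of $A$.

Every pinned closed loop has a mark. So each pinned pair at a vertex of $A$ lies on a portion of a strand which stays in $A$ and runs between two ends in $J(A)$. In particular $J(A)\neq\emptyset$. We can \emph{trace} these portions by starting from an end in $J(A)$, passing to its partner, and following the strand until the next end in $J(A)$. The tracing finds all pinned pairs at vertices of $A$, and so recovers $A$.

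Fix $\varepsilon>0$. Call $A$ \emph{bad} if more than $N^\varepsilon|J(A)|$ of its vertices are within distance $D$ of $T\setminus A$. We claim that for large $N$ and every $x\in\Lambda$,
\begin{equation}\label{eqbad}
\PP\big(B(x,N^{23})\text{ contains a bad set}\big)\leq N^{-1}.
\end{equation}

Let $\Delta=\lceil\log N\rceil$, and let $\mathcal D$ be the event that all degrees in $\Lambda\cap B(x,N^{23}+D)$ are at most $\Delta$. By \eqref{eqtail}, $\PP(\mathcal D^c)\leq N^{-2}$. We name a link end by its vertex, edge and label. On $\mathcal D$, the ends in $B(x,N^{23})$ have names in a fixed list of size at most $N^{24d}$. Fix a set $J$ of $b\geq1$ names from this list. Let $\mathcal B_J$ be the set of marked wirings in $\mathcal D$ having a bad set $A\subset B(x,N^{23})$ with $J(A)=J$.

Let $M=\lceil N^\varepsilon b/(4D+1)^d\rceil$. For $w\in\mathcal B_J$, choose by a fixed rule points $x_1,\dots,x_M\in A$ and $y_i\in(T\setminus A)\cap B(x_i,D)$ so that the balls $B(x_i,D)$ are disjoint. Let $\pi_i$ be a shortest lattice path from $y_i$ to $x_i$, stopped at its first vertex in $A$. It lies in $\Lambda\cap B(x_i,D)$ and has between $1$ and $dD$ edges.

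To \emph{insert the $i$-th hairpin}, we open the first pinned pair at $y_i$ and let its strand make a detour along $\pi_i$ and back. The detour uses two new unmarked links on each edge of $\pi_i$, and these receive the highest labels. On each of these edges the probability of the configuration is multiplied by at least $\beta^2(1-p)^2(\Delta+2)^{-2}$. At each vertex of $\pi_i$ it is multiplied by at least $(\Delta+3)^{-2}$. The total factor is therefore at least
$$\kappa:=(c/\Delta)^{6dD}=N^{-o(1)}.$$
For $I\subset\{1,\dots,M\}$, let $w^I$ be the result of inserting the hairpins indexed by $I$. Then $\PP(w^I)\geq\kappa^{|I|}\PP(w)$.

The insertions change no existing pair at a vertex of $A$. So the tracing from $J$ finds the same pairs in $w^I$ as in $w$, and recovers $A$. The pinned pairs of $w^I$ at vertices of $A$ which it does not find are exactly the tips of the hairpins. Thus $w^I$ determines these tips and $|I|$. If we also know the lengths of the hairpins, we recover $w$ and $I$. Each image therefore has at most $(dD)^{|I|}$ preimages $(w,I)$, and
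$$\PP(\mathcal B_J)\Big(1+\frac\kappa{dD}\Big)^M\leq\sum_{w\in\mathcal B_J}\sum_I(dD)^{-|I|}\,\PP(w^I)\leq1.$$
Hence $\PP(\mathcal B_J)\leq\exp(-N^{\varepsilon/2}b)$ for large $N$. There are at most $N^{24db}$ sets $J$ of size $b$, and summing over $b\geq1$ proves \eqref{eqbad}.

A piece containing $x$ lies in $B(x,N^{23})$. So by \eqref{eqbad} the bad pieces have at most $|\Lambda|/N$ vertices in expectation. The other pieces contain at most $N^\varepsilon\sum_A|J(A)|$ seam vertices, where the sum is over all pieces. Finally,
$$\sum_A|J(A)|\leq\frac{2\vol(T)}N+2\#\{\text{marked links}\}+\#\{\text{outer links}\},$$
and the right side has expectation at most $C|\Lambda|/N$ when $n\geq N$. As $\varepsilon$ was arbitrary, the proposition follows.\qed

\subsection{Uniform arborescences}
Let $G$ be a finite, strongly connected directed multigraph without self-loops, in which each vertex has equal in-degree and out-degree. Fix a root $r$. An edge $f$ goes from $f^-$ to $f^+$. Edges leaving $r$ are \emph{sources}, and edges entering $r$ are \emph{sinks}. Here $\vol(A)$ is the sum of the in-degrees and out-degrees over $A$.

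The random walk on $G$ follows a uniformly chosen outgoing edge at each step. For a set $A$ of vertices with $r\notin A$, let $\varphi_A(x)$ be the probability that the walk from $x$ visits $A$ before $r$. In particular $\varphi_A(r)=0$. Define
$$\capa(A)=\sum_{b\text{ source}}\varphi_A(b^+).$$
The degree condition gives $\sum_f(g(f^+)-g(f^-))^2=2\sum_fg(f^-)(g(f^-)-g(f^+))$ for every function $g$. Take $g=1-\varphi_A$ and group the terms on the right by $f^-$. Only $f^-=r$ contributes, so
\begin{equation}\label{eqenergy}
\sum_f\big(\varphi_A(f^+)-\varphi_A(f^-)\big)^2=2\capa(A).
\end{equation}

An \emph{arborescence} consists of one outgoing edge at each vertex other than $r$, chosen so that following these edges always leads to $r$. Let $F$ be a uniform arborescence. For a sink $e$, let $\mathcal C_e$ be the set of vertices whose path to $r$ in $F$ ends with $e$.

\begin{lemma}\label{lemforest}
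For every sink $e$ and all integers $V,M\geq2$, there is an event $\Omega_e$ of probability at least $1-1/M$ such that
$$\EE\big[\capa(\mathcal C_e);\ \Omega_e,\ \vol(\mathcal C_e)\leq V\big]\leq4\sqrt{VM}.$$
\end{lemma}
\begin{proof}
Redirect $e$ to a new vertex $*$, and explore $\mathcal C_e$ starting from $A_0=\{*\}$. At step $i$, choose an untested edge $f_i$ from a vertex outside $A_i\cup\{r\}$ into $A_i$, and test whether $f_i\in F$. If so, put $A_{i+1}=A_i\cup\{f_i^-\}$. Otherwise call $f_i$ \emph{rejected} and put $A_{i+1}=A_i$. When no such edge is left, the explored set is $\mathcal C_e\cup\{*\}$ and we freeze the process. There are at most $1+\vol(\mathcal C_e)/2$ tests.

Let $\mathcal F_i$ record the first $i$ tests, and let $G_i$ be the graph without the edges they rejected. Given $\mathcal F_i$, the rest of $F$ is a uniform spanning forest of $G_i$ directed towards $A_i\cup\{r\}$. By Wilson's algorithm \cite{Wil96}, its path from any vertex is a loop-erased random walk. Thus $h_i(x):=\PP(x\in\mathcal C_e\mid\mathcal F_i)$ is the probability that the walk on $G_i$ from $x$ visits $A_i$ before $r$. The process
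$$Y_i=\sum_{b\text{ source}}h_i(b^+)$$
is a nonnegative martingale. Start one walk through each source of $G$ and stop it at $r$. Each edge is then traversed once in expectation, because the constant $1$ solves the linear equations which determine these expectations. Hence $Y_0=1$, and $\Omega_e:=\{\sup_iY_i\leq M\}$ has probability at least $1-1/M$.

Let $\omega_i$ be the sum, over all sources $b$, of the probability that the walk on $G_i$ from $b^+$ first enters $A_i\cup\{r\}$ through $f_i$. If $f_i$ is rejected, the walk on $G_{i+1}$ is the walk on $G_i$ restarted at $f_i^-$ whenever it tries to use $f_i$. So in this case
\begin{equation}\label{eqjump}
Y_i-Y_{i+1}=\omega_i\big(1-h_{i+1}(f_i^-)\big)=\omega_i\,\PP(f_i^-\notin\mathcal C_e\mid\mathcal F_{i+1}).
\end{equation}

A walk on $G$ counted in $\capa(\mathcal C_e)$ either starts in $\mathcal C_e$, or first enters it through a rejected edge $f_i$ with $f_i^-\notin\mathcal C_e$. In the second case its earlier steps avoid $\mathcal C_e$. Its path is therefore also counted in $\omega_i$, and is at least as likely in $G_i$ as in $G$. Consequently
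$$\capa(\mathcal C_e)\leq Y_\infty+\sum_i\omega_i\one\{f_i\text{ is rejected},\ f_i^-\notin\mathcal C_e\}.$$
Put $X_i=(Y_i-Y_{i+1})_+\one\{Y_i\leq M\}$. If $\vol(\mathcal C_e)\leq V$, there are at most $V$ tests. By \eqref{eqjump}, the expectation in the lemma is at most $1+\sum_{i<V}\EE X_i$.

Now apply the convex function $g(y)=e^{-y/M}$ to the martingale. Since $g''\geq1/(3M^2)$ on $[0,M]$,
$$\EE g(Y_{i+1})-\EE g(Y_i)\geq\frac{\EE X_i^2}{6M^2}.$$
The left sides sum to at most $1-e^{-1/M}\leq1/M$, so $\sum_i\EE X_i^2\leq6M$. By the Cauchy--Schwarz inequality, $1+\sum_{i<V}\EE X_i\leq1+\sqrt{6VM}\leq4\sqrt{VM}$.
\end{proof}

\subsection{Proof of Proposition \ref{propcore}}
We proceed in four steps.

\smallskip\noindent\emph{Step 1: reduction to loops with one mark.}
Every vertex of $T\setminus T_{p'}$ lies on a closed loop which has a $p$-mark and no $p'$-mark. Such loops with more than $\lambda$ links visit at most $C|\Lambda|(1-p')^\lambda\leq|\Lambda|/N$ vertices in expectation.

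Now condition on the wiring, fix a closed loop $\ell$ with $t\leq\lambda$ links, and condition on the marks outside $\ell$. The probability that $\ell$ has a $p$-mark and no $p'$-mark is
$$(1-p')^t-(1-p)^t\leq tp(1-p')^{t-1}\leq e^2\,tp(1-p)^{t-1},$$
where we used $t(p-p')\leq1$. The right side is $e^2$ times the probability that $\ell$ has exactly one $p$-mark. On both events the set of $p$-pinned links is the same, and hence so is $T^*$. It is therefore enough to bound $\EE X$, where
$$X=\sum_\ell\#\{x\in T^*:\ell\text{ visits }x\}$$
and the sum is over closed loops with at most $\lambda$ links and exactly one $p$-mark.

\smallskip\noindent\emph{Step 2: from loops to arborescences.}
Cut each marked link at its midpoint into two edges. Identify all cut points, and all endpoints of outer links outside $\Lambda$, to a single vertex $r$. The pinned strands then break into trails from $r$ to $r$, which we call \emph{arcs}. Orient each arc by a fair coin. This gives a directed multigraph $G$ on $T\cup\{r\}$ as in the previous subsection, and the two definitions of $\vol$ agree.

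Let $\mathcal H$ record the current, the marks, the set of pinned links and the orientations of the edges of $G$. Given $\mathcal H$, the arcs form a uniform decomposition of $G$ into directed trails which meet $r$ exactly at their two ends. Indeed, every such decomposition is compatible with $\mathcal H$, and neither the probability of a wiring nor the number of arcs depends on the pairings.

Fix an order of the sources and concatenate the arcs in this order. We get a uniform Eulerian circuit among those which use the sources in this order. The BEST bijection \cite{AB51} encodes such a circuit by the arborescence of last exits, together with an arbitrary ordering of the other outgoing edges at each $x\neq r$. So the last exits form a uniform arborescence. If $x$ lies on the last arc, then so does the last exit from $x$. Hence, if the last arc ends with the sink $e$, all its vertices other than $r$ belong to $\mathcal C_e$.

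Call a sink \emph{marked} if it is half of a marked link. A loop counted in $X$ is a single arc, which starts with one half of a marked link and ends with the other. We apply the previous paragraph to each marked link separately, placing its source last. This yields
\begin{equation}\label{eqX}
\EE X\leq\EE\sum_{e\text{ marked sink}}\min\big(\lambda,|\mathcal C_e\cap T^*|\big),
\end{equation}
where $F$ is now a uniform arborescence of $G$, independent of everything else given $\mathcal H$.

\smallskip\noindent\emph{Step 3: subsets of the core have large capacity.}
A \emph{run} is a sequence of $\lambda$ distinct, consecutive, unmarked inner links of a strand. Call a vertex \emph{exceptional} if it is within distance $N^{23}$ of a run. The expected number of runs is at most $C|\Lambda|e^{-\log^2N}$. So the expected number of exceptional vertices is at most $N^{-9}|\Lambda|$.

We claim that if $e^-$ is not exceptional and $\capa(\mathcal C_e)\leq N^6$, then
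\begin{equation}\label{eqcap}
|\mathcal C_e\cap T^*|\leq8N^2\capa(\mathcal C_e).
\end{equation}
We may assume that $\mathcal C_e\neq\emptyset$. It is then connected in $T$ and contains $e^-$. Write $\varphi=\varphi_{\mathcal C_e}$.

An arc which visits $B(e^-,N^{23})$ has at most $\lambda+1$ edges and at most $\lambda$ vertices other than $r$. We apply the Cauchy--Schwarz inequality along each such arc, using $\varphi(r)=0$. The arcs are edge-disjoint, so \eqref{eqenergy} gives
$$\sum_{x\in T\cap B(e^-,N^{23})}\varphi(x)^2\leq2\lambda(\lambda+1)\capa(\mathcal C_e)\leq4\lambda^2N^6.$$
Thus $\varphi>1/2$ at no more than $16\lambda^2N^6<N^{23}$ vertices of this ball. Let $U$ be the component of $\{\varphi>1/2\}$ in $T$ which contains $\mathcal C_e$. It cannot leave the ball, so $|U|<N^{23}$.

Let $\psi=(\varphi-\frac12)\one_U$. Along every edge of $T$, the function $\psi$ changes by no more than $\varphi$ does. For a marked link $xy$ we have $(\varphi(x)-\varphi(y))^2\leq\varphi(x)^2+\varphi(y)^2$, which is the contribution of its two halves to \eqref{eqenergy}. Hence the sum of $(\psi(x)-\psi(y))^2$ over the edges of $T$ is at most $2\capa(\mathcal C_e)$.

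Put $\Sigma=\sum_{x\in T^*}\deg_T(x)\psi(x)^2$. We apply \eqref{eqexp} to the sets $\{x\in T^*:\psi(x)^2>t\}$ and integrate over $t>0$. Together with the Cauchy--Schwarz inequality, this gives
$$\frac\Sigma N\leq\sum_{xy\text{ edge in }T^*}|\psi(x)^2-\psi(y)^2|\leq\sqrt{2\capa(\mathcal C_e)}\,\sqrt{2\Sigma}.$$
So $\Sigma\leq4N^2\capa(\mathcal C_e)$. As $\Sigma\geq|\mathcal C_e\cap T^*|/2$, this proves \eqref{eqcap}.

\smallskip\noindent\emph{Step 4: summation.}
The expected number of marked sinks is at most $CN^{-8}|\Lambda|$. Apply Lemma \ref{lemforest} given $\mathcal H$, with $V=N^9$ and $M=N$, so that $\sqrt{VM}=N^5$. Among the marked sinks with $\mathcal C_e\neq\emptyset$, discard those for which one of the following holds:
\begin{itemize}
\item $e^-$ is exceptional;
\item $\vol(\mathcal C_e)>N^9$;
\item $\Omega_e$ fails;
\item $\Omega_e$ holds and $\vol(\mathcal C_e)\leq N^9$, but $\capa(\mathcal C_e)>N^6$.
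\end{itemize}
Each class has expected size at most $CN^{-9}|\Lambda|$. For the first two this holds because the sets $\mathcal C_e$ are disjoint. For the last two it follows from Lemma \ref{lemforest} and Markov's inequality. So the discarded sinks contribute at most $C\lambda N^{-9}|\Lambda|$ to \eqref{eqX}. By \eqref{eqcap} and Lemma \ref{lemforest}, the others contribute at most $8N^2\cdot4N^5\cdot CN^{-8}|\Lambda|$. Both terms are at most $CN^{-1}(\log N)^2|\Lambda|$.\qed

\section{Existence of infinite loops}\label{secinf}
\subsection{A random plane}
Let $o$ be uniform in $B(0,n/2)$, and let $\xi_1,\xi_2$ be uniform in $[0,1]^d$. We take them independent of each other, of the wiring and of the marks. For $v=(v_1,v_2)\in\Z^2$, put
$$\Phi(v)=o+\lfloor v_1\xi_1+v_2\xi_2\rfloor,$$
with integer parts taken coordinatewise. Then $|\Phi(v)-\Phi(v')|\leq2|v-v'|$. For $v\neq v'$ and all $x,y\in\Z^d$,
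\begin{equation}\label{eqplane}
\PP(\Phi(v)=x)\leq\frac C{|\Lambda|},\qquad\PP(\Phi(v)=x,\ \Phi(v')=y)\leq\frac C{|\Lambda|\,|v-v'|^d}.
\end{equation}
The first bound holds even given $\xi_1$ and $\xi_2$. For the second, note that the value of $\Phi(v)-\Phi(v')$ confines each coordinate of $(v_1-v_1')\xi_1+(v_2-v_2')\xi_2$ to an interval of length $2$.

We use the scales
$$L_j=j^{36},\qquad N_j=j^{75}.$$
Let $p_j,\lambda_j,K_j,D_j$ be given by \eqref{eqpar} with $N=N_j$. We call the pieces, the seam vertices and the core $T^*_j$ of $T_{p_j}$ those of \emph{level $j$}. For large $j$,
$$p_j-p_{j+1}\leq\frac{600p_j}j\leq\frac1{\lambda_j},\qquad4L_j\geq3L_{j+1},\qquad\beta(1-p_j)\geq\beta_1.$$

Say that $v\in\Z^2$ is \emph{$j$-near} a set if $\Phi(v)$ is within distance $K_j+2$ of it. Call $v$ \emph{$j$-occupied} if it is $j$-near $T_{p_j}$, and \emph{$j$-vacant} otherwise. Let $Q_j=\{v\in\Z^2:|v|\leq4L_j\}$. A $*$-path in $\Z^2$ is a path which may also take diagonal steps.

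Fix $j_0$. For $j\geq j_0$, let $\mathcal G_j$ be the event that the following three conditions hold.
\begin{enumerate}[(i)]
\item No $j$-vacant $*$-path in $Q_j$ has its endpoints at distance $L_j$ or more.
\item No point of $Q_j$ is $j$-near a seam vertex of level $j$, or $j$-near $T^*_j\setminus T_{p_{j+1}}$.
\item No two points $v,v'$ with $|v|=L_{j_0}$ and $|v'|=4L_j$ are $j$-near the same piece of level $j$.
\end{enumerate}

\begin{lemma}\label{lemgood}
If $j_0$ is large, then for every $j\geq j_0$ we have $\PP(\mathcal G_j^c)\leq j^{-2}$ for all sufficiently large $n$.
\end{lemma}
\begin{proof}
We drop the index $j$ from $L$, $N$, $K$ and $p$. Take $n\geq N$ so large that $B(\Phi(v),K+2)\subset\Lambda$ for all $v\in Q_j$.

If (i) fails, there is a self-avoiding vacant $*$-path in $Q_j$ between points $v,v'$ with $|v-v'|\geq L$. It has at most $(8L+1)^2\leq N$ points. By Lemma \ref{lemtube} and monotonicity in the temperature,
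$$\langle\sigma_{\Phi(v)}\sigma_{\Phi(v')}\rangle^0_{\Lambda\setminus T_p,\beta(1-p)}\geq e^{-CK}.$$
We sum over $v,v'$ and use Markov's inequality, \eqref{eqplane} and Proposition \ref{propsus}. The probability that (i) fails is then at most
$$e^{CK}L^{4-d}N^{16}\leq j^{-456+o(1)}.$$

By \eqref{eqplane} and Propositions \ref{propseam} and \ref{propcore}, condition (ii) fails with probability at most
$$CL^2K^dN^{-1+o(1)}=j^{-3+o(1)}.$$

At most $CK^{2d}N^{23}|\Lambda|$ pairs of vertices are within distance $K+2$ of a common piece, and (iii) concerns at most $CL^2$ pairs $v,v'$. By \eqref{eqplane} and $d\geq50$, it fails with probability at most
$$CK^{2d}L^{2-d}N^{23}\leq j^{-36\cdot48+75\cdot23+o(1)}=j^{-3+o(1)}.\qedhere$$
\end{proof}

\begin{lemma}\label{lemind}
Let $j_0$ be large and $j_1\geq j_0$. On the event $\bigcap_{j=j_0}^{j_1}\mathcal G_j$, the set $T_{p_{j_1}}$ meets $B(o,3L_{j_0})$.
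\end{lemma}
\begin{proof}
By planar duality, condition (i) of $\mathcal G_j$ provides two $j$-occupied nearest-neighbour paths. The first is a circuit around the origin in $\{2L_j\leq|v|\leq3L_j\}$. The second is a left-right crossing of $[L_j,4L_j]\times[-L_j,L_j]$, and it meets the circuit.

Let $v_0$ be the left endpoint of the crossing at level $j_0$. Choose $x_0\in T_{p_{j_0}}$ within distance $K_{j_0}+2$ of $\Phi(v_0)$. Then $|v_0|=L_{j_0}$ and $x_0\in B(o,3L_{j_0})$. We prove the following by induction on $j\in[j_0,j_1]$: the vertex $x_0$ belongs to $T_{p_j}$, and a $j$-occupied path in $Q_j$ joins $v_0$ to $\{|v|=4L_j\}$. This holds for $j=j_0$.

Assume it for some $j<j_1$. For each point $v$ of the path, choose a \emph{witness} in $T_{p_j}$ within distance $K_j+2$ of $\Phi(v)$, taking $x_0$ as the witness of $v_0$. Consecutive witnesses are within distance $D_j$ of each other. If two of them were in different parts of the partition of level $j$, one would be a seam vertex, contrary to (ii). So all witnesses lie in one part, and by (iii) this part is the core. By (ii) again, they all belong to $T_{p_{j+1}}$.

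Thus $x_0\in T_{p_{j+1}}$, and the path is $(j+1)$-occupied. Since $4L_j\geq3L_{j+1}$, it meets the circuit of level $j+1$. Following that circuit and then the crossing of level $j+1$, we reach $\{|v|=4L_{j+1}\}$. This completes the induction.
\end{proof}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $j_0$ be large and $R=3L_{j_0}$. Fix $j_1\geq j_0$ and $t\geq1$. By Lemmas \ref{lemgood} and \ref{lemind}, for all large $n$,
$$\PP\big(T_{p_{j_1}}\cap B(o,R)\neq\emptyset\big)\geq1-\sum_{j\geq j_0}j^{-2}\geq1-\frac2{j_0}.$$
If $n>2(R+t+1)$, a pinned strand with at most $t$ links which visits $B(o,R)$ cannot contain an outer link. It must then have a marked link in $B(o,R+t)$, and such a link exists with probability at most $C(R+t)^dp_{j_1}$.

The event that a strand with more than $t$ links visits $B(o,R)$ is local. Letting $n\to\infty$, we get
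$$\PP_\beta\big(\text{a strand with more than $t$ links visits }B(0,R)\big)\geq1-\frac2{j_0}-C(R+t)^dp_{j_1}.$$
Now let $j_1\to\infty$ and then $t\to\infty$. Only finitely many strands visit $B(0,R)$, so one of them is infinite with probability at least $1-2/j_0$. Since $R=3j_0^{36}$, this proves the bound for these radii. The general case follows by monotonicity in $R$, after increasing $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $\beta>\beta_c$, let $R\to\infty$ in Theorem \ref{thm2}. For $\beta\leq\beta_c$ the spontaneous magnetization vanishes; at $\beta_c$ this is the theorem of \cite{ADS15}. So the wired FK-Ising model has no infinite cluster. That model stochastically dominates the set of edges with $m_e>0$ \cite{LW16}. Hence all clusters of the current are finite, and so are all loops.
\end{proof}

\end{document}
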